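\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,fullpage}
\def\R{\mathbb{R}}
\def\a{\alpha}
\def\e{\epsilon}
\def\l{\lambda}
\def\p{\partial}
\def\Var{\mathrm{Var}}
\def\qed{\ensuremath{\quad\Box}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}

\title{Absence of Shock Formation in Linearly Degenerate Hyperbolic Systems in One Space Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that a bounded smooth solution of a totally linearly degenerate hyperbolic system in one space dimension cannot break down into a profile of bounded variation, whatever the number of unknowns and the size of the data. This settles, in one dimension, the part of Majda's conjecture which says that such systems do not form shocks.
\end{abstract}

\section{Introduction}

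\noindent The relativistic string, Born--Infeld electrodynamics and the Chaplygin gas share the property that no wave alters its own speed. Such systems are called totally linearly degenerate. Majda (\cite{ma}, p.~89; see also \cite{bre}) conjectured that their smooth solutions typically exist as long as they stay in a compact set of states, and in particular that shocks never form from smooth data. We prove the assertion on shocks for all such systems in one space dimension. A shock, or the cusp that precedes it, is understood as usual to be a singularity of a function of bounded variation. Our main result, Theorem \ref{main}, says that a bounded smooth solution can be continued past the time $T$ if its limit at $T$ has locally bounded variation. No uniform bound for the variation before $T$ is assumed. Consequently, admissible $BV$ solutions with smooth data are smooth for all time. For arbitrary hyperbolic systems the same proof shows that breakdown into a $BV$ profile always involves the focusing of a family which is not linearly degenerate. We do not prove the stronger assertion that boundedness alone permits continuation. An example in Section 4 shows that, at least without conservation form, this needs a further hypothesis.

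\bigskip

\noindent Earlier positive results for large data rely on a special structure of the system. They cover diagonal and rich systems (\cite{rs}, \cite{se}, \cite{lp}) and certain block systems (Li, Peng, Yang and Zhou \cite{lpyz}, who describe the general case as open; see also \cite{li}). For general linearly degenerate systems, Bressan \cite{br} proved global regularity when the total variation is small (see also \cite{zh}), and Qu \cite{qu} showed that the $W^{1,p}$ norms with $1<p\le\infty$ blow up simultaneously. A bound with $p>1$ makes the variation small on short intervals. The case $p=1$ is different: the total variation is scale invariant, it could concentrate at a point, and it can be amplified by resonance even for small amplitudes (\cite{jmr}). We close this gap, and we need finite variation only on one side of the point, or along a single characteristic.

\bigskip

\noindent The method comes from M\"uller's global existence theorem for strings \cite{mu}, which builds on the work of Gu \cite{gu}. There each null derivative is transported along the characteristics of the other family. A time function on the target bounds the length of the image of every characteristic, and the transport equation turns this integral bound into a pointwise one. We use the same passage from lengths to pointwise bounds. In place of the time function, we show that finite length spreads from one characteristic to the next, all the way around the point in question. For this we combine the interaction estimate of Glimm \cite{gl}, in its version for smooth solutions (\cite{sc}, \cite{br}, \cite{zh}), with the familiar device of solving sideways. The resulting criterion is similar in spirit to the endpoint criterion of \cite{ess} for the Navier--Stokes equations.

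\section{General facts}

\noindent Let $\Omega\subset\R^n$ be open and let $A:\Omega\to\R^{n\times n}$ be smooth. We consider
\begin{equation}\label{sys}
u_t+A(u)u_x=0 .
\end{equation}

\begin{Definition}
The system is called hyperbolic if $A(u)$ is diagonalizable with real eigenvalues $\l_1(u)<\dots<\l_m(u)$ of constant multiplicities. Let $\Pi_k(u)$ be the spectral projections. The $k$-th family is linearly degenerate if $D\l_k\,\Pi_k=0$ on $\Omega$. The system is totally linearly degenerate if this holds for all $k$.
\end{Definition}

\noindent All systems below are hyperbolic, so $\l_k$ and $\Pi_k$ are smooth and $\sum_k\Pi_k^T\Pi_k$ is a symmetrizer. By a {\em smooth datum} we mean a map $u_0:\R\to\Omega$ such that, for some $\bar u\in\Omega$, the difference $u_0-\bar u$ lies in every $H^s$. We recall Theorems 2.1 and 2.2 of \cite{ma}.

\begin{Theorem}\label{loc}
A smooth datum has a unique maximal smooth solution with $u-\bar u\in C([0,T),H^s)$ for all $s$. If $T<\infty$ and $u$ takes its values in a compact subset of $\Omega$, then $u_x$ is unbounded on $[0,T)\times\R$.
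\end{Theorem}

\noindent From now on $T<\infty$, and $u$ is any smooth solution on $[0,T)\times\R$ with values in a compact set $K\subset\Omega$. Fix $\Lambda>\max_k\max_K|\l_k|$. Constants $C,C_0,C_1,\e_0$ depend only on $A$ and $K$.

The $k$-characteristics $t\mapsto X_k(t,\a)$ are defined by $\p_tX_k=\l_k(u)$ and $X_k(0,\a)=\a$. For $t<T$ the map $X_k(t,\cdot)$ is an increasing diffeomorphism of $\R$. Its inverse $\a_k(t,\cdot)$ is the {\em label}. We regard $J_k=\p_\a X_k>0$ as a function of $(t,x)$ and write $D_k=\p_t+\l_k\p_x$. Then
\begin{equation}\label{labels}
d\a_k=\frac{dx-\l_k\,dt}{J_k},\qquad D_j\a_k=\frac{\l_j-\l_k}{J_k},\qquad D_k\log J_k=\p_x\big(\l_k(u)\big).
\end{equation}
Every characteristic has an endpoint on $\{t=T\}$. Conversely, every point of this line is the endpoint of some $k$-characteristic, since $X_k(T,\cdot)$ is continuous and differs from the identity by at most $\Lambda T$.

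The {\em length} of a curve $c$ in the strip will always mean the length of its image,
$$\ell(c)=\int_c|du| .$$
For horizontal segments we write $\Var(t;a,b)=\int_a^b|u_x(t,x)|\,dx$.

Following John \cite{jo}, we split $u_x$ into the waves $w_k=\Pi_k(u)u_x$. We put $W_k=J_kw_k$ and $|w|=\max_k|w_k|$.

\begin{Lemma}\label{transport}
We have $\Pi_k\,du=W_k\,d\a_k$, and hence $du=\sum_kW_k\,d\a_k$. Moreover
\begin{equation}\label{tr}
D_kW_k=J_kF_k,\qquad |F_k|\le C\sum_{i<j}|w_i||w_j|,\qquad |F_k|\le C\,|w|\,|D_ku| .
\end{equation}
If the $k$-th family is linearly degenerate, then $|D_k\log J_k|\le C|D_ku|$.
\end{Lemma}

\noindent {\em Proof.} By (\ref{sys}), $\Pi_k\,du=w_k(dx-\l_k\,dt)$, which is the first claim. Taking the exterior derivative of this identity gives
$$\p_tw_k+\p_x(\l_kw_k)=\sum_{i\ne j}(\l_j-\l_i)\,(D\Pi_k\,w_i)\,w_j=:F_k .$$
By (\ref{labels}) the left side equals $J_k^{-1}D_kW_k$. Next, $D_ku=\sum_j(\l_k-\l_j)w_j$. Applying $\Pi_j$ we find $|w_j|\le C|D_ku|$ for $j\ne k$. Each product in $F_k$ has a factor whose index is not $k$, and (\ref{tr}) follows. Finally $\p_x(\l_k(u))=\sum_jD\l_k\,w_j$, and linear degeneracy removes the term $j=k$. \qed

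\begin{Definition}
A point $P=(T,x_0)$ is regular if $u_x$ is bounded near $P$, and singular otherwise. The $k$-th family focuses at $P$ if every neighbourhood of $P$ contains $k$-characteristic segments, with lower end $Z$ and upper end $Z'$, for which $J_k(Z')/J_k(Z)$ is arbitrarily small.
\end{Definition}

\noindent Near a regular point $u_{xx}$ is bounded as well. Indeed, differentiating (\ref{sys}) twice gives $|D_k(\Pi_ku_{xx})|\le C(|u_x||u_{xx}|+|u_x|^3)$, and Gronwall's inequality applies in a small domain of determinacy. Thus $u$ and $u_x$ extend continuously to the regular points. These form an open subset of $\{t=T\}$, on which we write $u(T,\cdot)$ for the extension.

Our local results hold under the following condition on $P$.

\medskip

\noindent {\bf (H)} Each family is linearly degenerate or does not focus at $P$.

\medskip

\noindent For a totally linearly degenerate system, (H) holds at every point. By the last statement of Lemma \ref{transport}, (H) provides a neighbourhood $U$ of $P$ and a number $\kappa>0$ such that
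\begin{equation}\label{kappa}
J_k(Z')\ge\kappa J_k(Z)
\end{equation}
for all $k$ and all $k$-characteristic segments in $U$ of length $\ell\le1$, with lower end $Z$ and upper end $Z'$. This is the only way in which (H) will be used.

\section{Small variation. Local estimates}

\noindent We begin with the case in which no variation concentrates at $P$. For linearly degenerate systems the following is essentially the result of \cite{br}.

\begin{Theorem}\label{small}
Let $P=(T,x_0)$ satisfy (H). If
$$\Var\big(t;\,x_0-2\Lambda(T-t),\,x_0+2\Lambda(T-t)\big)\to0\qquad\text{as }t\to T,$$
then $P$ is regular.
\end{Theorem}

\noindent We derive it from an estimate for lengths. It will be essential later that in this estimate some families may take their data from the future and others from the past.

\begin{Definition}
Let $S\subset[0,T)\times\R$ be a finite union of compact $C^1$ arcs. A compact set $\Delta\subset[0,T)\times\R$ is governed by $S$ if, for each $k$, every point of $\Delta$ is joined to $S$ by a $k$-characteristic segment lying in $\Delta$. The segment may run upwards or downwards, or be a single point.
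\end{Definition}

\begin{Lemma}\label{inter}
There are $\e_0>0$ and $C_1\le1/\e_0$ with the following property. Let $\Delta_s$, $s_0\le s\le s_1$, be an increasing family of compact sets governed by $S$, whose area is continuous in $s$ and vanishes at $s_0$. If $0<\e\le\e_0$ and $\ell(S)\le\e$, then $\ell(c)\le C_1\e$ for every horizontal or characteristic segment $c\subset\Delta_{s_1}$.
\end{Lemma}

\noindent {\em Proof.} Fix $s$. Let $M_k(\a)$ be the maximum of $|W_k|$ on $\Delta_s\cap\{\a_k=\a\}$, or zero if this set is empty. It is an upper semicontinuous function of $\a$. Put
$$V(s)=\sum_k\int M_k(\a)\,d\a,\qquad Q(s)=\iint_{\Delta_s}\sum_{i<j}|w_i||w_j|\,dx\,dt .$$
For $i\ne j$ the map $(t,x)\mapsto(\a_i,\a_j)$ is injective, because $\a_j$ is strictly monotone along $i$-characteristics. Its Jacobian has modulus $|\l_i-\l_j|/(J_iJ_j)$. Changing variables,
$$\iint_{\Delta_s}|w_i||w_j|\,dx\,dt\le C\iint M_i(\a_i)M_j(\a_j)\,d\a_i\,d\a_j ,$$
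so $Q\le CV^2$.

On the other hand, integrate (\ref{tr}) along the segments that join the points of $\Delta_s$ to $S$. This gives
$$M_k(\a)\le\sum_{Z\in S,\ \a_k(Z)=\a}|W_k(Z)|+\int_{\Delta_s\cap\{\a_k=\a\}}J_k|F_k|\,dt .$$
Now integrate over $\a$. By the area formula the first term contributes $\int_S|W_k|\,|d\a_k|=\int_S|\Pi_k\,du|\le C\e$. The second contributes $\iint_{\Delta_s}|F_k|\,dx\,dt\le CQ$. Hence
$$V\le C(\e+Q),\qquad Q\le C_0(\e+Q)^2 .$$
If $\e\le1/(8C_0)$, the last inequality excludes the value $Q=\e$. Since $Q$ is continuous and $Q(s_0)=0$, we get $Q(s_1)<\e$, and so $V(s_1)\le C_1\e$.

Along a horizontal or characteristic segment $c$, each label is strictly monotone or constant. Therefore $\ell(c)\le\sum_k\int_c|W_k|\,|d\a_k|\le V(s_1)$. Finally we decrease $\e_0$ so that $C_1\e_0\le1$. \qed

\bigskip

\noindent {\em Proof of Theorem \ref{small}.} Let $0<\e\le\e_0$. For $t_0$ close to $T$ the trapezoids
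$$\Delta_s=\{t_0\le t\le s,\ |x-x_0|\le\Lambda(2T-t_0-t)\},\qquad t_0\le s<T,$$
lie in $U$, and their common base $S$ has $\ell(S)\le\e$. They are governed by $S$, since all characteristics stay inside when followed downwards. By Lemma \ref{inter}, their characteristic segments have length at most $C_1\e\le1$.

Let $N(s)$ be the maximum of $|w|$ on $\Delta_s$. Integrate (\ref{tr}) from the base to a point $Z'\in\Delta_s$, divide by $J_k(Z')$ and use (\ref{kappa}):
$$|w_k(Z')|\le\kappa^{-1}\Big(N(t_0)+\int|F_k|\,dt\Big)\le\kappa^{-1}\big(N(t_0)+CC_1\e\,N(s)\big).$$
If $\e$ was chosen with $CC_1\e\le\kappa/2$, then $N(s)\le2N(t_0)/\kappa$ for all $s<T$. The trapezoids cover the part of a neighbourhood of $P$ where $t<T$, so $P$ is regular. \qed

\section{Characteristics of finite length. Local regularity}

\noindent Now we drop the smallness assumption. Nothing will be assumed about the variation of $u$ off one curve.

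\begin{Theorem}\label{one}
Let $P$ satisfy (H). If one characteristic ending at $P$ has finite length, then $P$ is regular.
\end{Theorem}

\noindent The theorem follows by repeating one step, which leads from a characteristic to its neighbour.

\begin{Lemma}\label{sweep}
Let $P$ satisfy (H), and let $x=\gamma(t)$ be a $k$-characteristic of finite length ending at $P$.

(i) If $k<m$, there is a $(k+1)$-characteristic $\beta\le\gamma$ of finite length ending at $P$, and $\Var(t;\beta(t),\gamma(t))\to0$ as $t\to T$.

(ii) If $k=m$, then $\Var\big(t;\gamma(t)-3\Lambda(T-t),\gamma(t)\big)\to0$ as $t\to T$.
\end{Lemma}

\noindent {\em Proof.} Let $a$ be the label of $\gamma$ and let $0<\e\le\e_0$. First choose $t_0$ so that $\gamma|_{[t_0,T)}$ has length at most $\e/2$. Since $u(t_0,\cdot)$ is smooth, we can then choose $a'<a$ so that the segment
$$I=\{t_0\}\times[X_k(t_0,a'),\gamma(t_0)]$$
has $\ell(I)\le\e/2$. Put $d=\gamma(t_0)-X_k(t_0,a')>0$. We take $T-t_0$ and $d$ so small that the strip $\{t_0\le t<T,\ a'\le\a_k\le a\}$ lies in $U$.

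If $k<m$, put $b(s)=\a_{k+1}(s,\gamma(s))$. By (\ref{labels}) this is a decreasing function of $s$. For $t_0\le s<T$ define
$$\Delta_s=\{t_0\le t\le s,\quad a'\le\a_k\le a,\quad\a_{k+1}\ge b(s)\},$$
omitting the last condition if $k=m$. These compact sets increase with $s$. Their area is continuous in $s$ and vanishes at $s=t_0$.

We claim that $\Delta_s$ is governed by $I\cup\gamma|_{[t_0,s]}$. Take a point of $\Delta_s$ and a family $j$, and use (\ref{labels}).

\begin{itemize}
\item If $j\le k$, follow the $j$-characteristic {\em downwards}. Neither $\a_k$ nor $\a_{k+1}$ decreases. So the curve stays in $\Delta_s$ until it reaches $\gamma$ or $I$.
\item If $j>k$, follow it {\em upwards}. Again neither label decreases. So the curve stays in $\Delta_s$ until it reaches $\gamma$ or the line $t=s$. But $\Delta_s$ meets this line only in the point $(s,\gamma(s))$.
\end{itemize}

\noindent This proves the claim. By Lemma \ref{inter},
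\begin{equation}\label{short}
\ell(c)\le C_1\e\le1\quad\text{for all horizontal or characteristic segments }c\subset\Delta_s,\ \ s<T .
\end{equation}

Next we show that the strip does not close up. Suppose that $(t,X_k(t,a'))\in\Delta_s$. As $\a_{k+1}$ increases with $x$, the whole section of the strip at time $t$ lies in $\Delta_s$. So do the $k$-characteristics from this section down to $I$. By (\ref{short}) and (\ref{kappa}),
\begin{equation}\label{width}
\gamma(t)-X_k(t,a')=\int_{a'}^a\p_\a X_k(t,\a)\,d\a\ge\kappa d .
\end{equation}

If $k=m$, this applies to all $t\in[t_0,T)$. Hence $\Var(t;\gamma(t)-\kappa d,\gamma(t))\le C_1\e$ for all these $t$. Since $3\Lambda(T-t)<\kappa d$ for $t$ near $T$, and $\e$ is arbitrary, (ii) follows.

Let $k<m$, and let $\beta_s=X_{k+1}(\cdot,b(s))$ be the $(k+1)$-characteristic through $(s,\gamma(s))$. Then
\begin{equation}\label{near}
0\le\gamma(t)-\beta_s(t)\le2\Lambda(T-t)\qquad\text{for }t\le s .
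\end{equation}
Choose $t_1\in(t_0,T)$ with $2\Lambda(T-t_1)<\kappa d$, and let $t_1\le t\le s$. If we had $\beta_s(t)\le X_k(t,a')$, the point $(t,X_k(t,a'))$ would lie in $\Delta_s$, and (\ref{width}) would contradict (\ref{near}). So the section of $\Delta_s$ at time $t$ is exactly $[\beta_s(t),\gamma(t)]$. Now (\ref{short}) yields
$$\ell(\beta_s|_{[t_1,s]})\le C_1\e,\qquad\Var(t;\beta_s(t),\gamma(t))\le C_1\e\quad(t_1\le t\le s).$$

As $s\to T$, the bounded monotone function $b(s)$ has a limit $b$, which does not depend on $\e$. The curves $\beta_s$ converge to $\beta=X_{k+1}(\cdot,b)$ in $C^1$ on compact subintervals of $[0,T)$, and $\beta$ ends at $P$ by (\ref{near}). The two bounds pass to the limit. The first shows that $\beta$ has finite length. The second gives $\limsup_{t\to T}\Var(t;\beta(t),\gamma(t))\le C_1\e$ for every $\e$. \qed

\bigskip

\noindent {\em Proof of Theorem \ref{one}.} The reflection $x\mapsto-x$ reverses the order of the families and preserves (H). So Lemma \ref{sweep} has a mirror image, which leads to the right from the family $k$ to the family $k-1$. Starting with the given characteristic and applying both versions repeatedly, we obtain characteristics $\gamma_m\le\dots\le\gamma_1$ of finite length, one from each family, all ending at $P$. Adding the variations between consecutive ones and those from (ii), we get
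$$\Var\big(t;\,\gamma_m(t)-3\Lambda(T-t),\,\gamma_1(t)+3\Lambda(T-t)\big)\to0 .$$
Since $|\gamma_j(t)-x_0|\le\Lambda(T-t)$, this interval contains the one in Theorem \ref{small}. Hence $P$ is regular. \qed

\bigskip

\noindent The hypothesis on the length cannot simply be omitted. We include an elementary illustration, for which no novelty is claimed. Put $z=T-t+ix$ and $u=z^i\in\mathbb{C}=\R^2$ for $|\arg z|<\pi$. This is a local diffeomorphism onto the annulus $\Omega=\{e^{-\pi}<|u|<e^{\pi}\}$, and two points have the same image only if their quotient is a power of $e^{2\pi}$. Such a dilation multiplies $u_t$ and $u_x$ by the same factor. Therefore $Au_x=-u_t$ and $Au_t=-u_x$ define a smooth matrix $A(u)$ on $\Omega$, with the constant eigenvalues $\pm1$. For $t<T$ the map $u$ solves (\ref{sys}) in a compact subset of $\Omega$, while $|u_x(t,0)|=1/(T-t)$. The singularity is not a shock: for $x>0$ the profile $u(T,x)=e^{-\pi/2}e^{i\log x}$ runs around a circle infinitely often.

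\section{Global continuation}

\noindent It remains to find a characteristic of finite length. This can be done from information at, or just before, the time $T$.

\begin{Theorem}\label{side}
Let $P=(T,x_0)$ satisfy (H). Then $P$ is regular if one of the following holds for some $\delta>0$:

(a) $\liminf_{t\to T}\Var(t;x_0,x_0+\delta)<\infty$;

(b) the points $(T,x)$ with $x_0<x\le x_0+\delta$ are regular, and $u(T,\cdot)$ has finite variation on $(x_0,x_0+\delta]$.

\noindent The same is true with intervals to the left of $x_0$.
\end{Theorem}

\noindent {\em Proof.} In both cases there are times $s_i\to T$ and a finite measure $\nu$ on $[x_0,x_0+\delta]$ such that
$$\limsup_{i\to\infty}\Var(s_i;a,b)\le\nu([a,b])\qquad\text{whenever }x_0<a<b\le x_0+\delta .$$
In case (a) let $\nu$ be a weak limit of the measures $|u_x(s_i,x)|\,dx$ along a sequence on which their masses are bounded. In case (b) take $\nu=|u_x(T,x)|\,dx$, and recall that $u_x$ extends continuously to the regular points.

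Choose $\rho\in(0,\delta]$ with $\nu((x_0,x_0+\rho])<\e_0$. An atom of $\nu$ at $x_0$ does not interfere with this. After passing to a subsequence, we find points $a_i\downarrow x_0$ with
$$a_i\le x_0+\rho/2,\qquad s_i\ge T/2,\qquad\Var(s_i;a_i,x_0+\rho)\le\e_0 .$$
Let $\beta_i$ be the $1$-characteristic through $(s_i,a_i)$. Put $\sigma_0=\min\{\rho/(4\Lambda),T/2\}$ and
$$\Delta_\sigma=\{s_i-\sigma\le t\le s_i,\ \ \beta_i(t)\le x\le x_0+\rho-\Lambda(s_i-t)\},\qquad0\le\sigma\le\sigma_0 .$$
Followed upwards, no characteristic leaves $\Delta_\sigma$ on the left, because $\a_1$ does not decrease along it. None leaves on the right, by the choice of $\Lambda$. So these sets are governed by their top side, which has length at most $\e_0$. By the choice of $\sigma_0$, the arc $\beta_i|_{[s_i-\sigma_0,s_i]}$ lies in $\Delta_{\sigma_0}$. By Lemma \ref{inter} it has length at most $1$.

The labels of the $\beta_i$ are bounded. So a subsequence converges to a $1$-characteristic $\beta$, in $C^1$ on compact subintervals of $[0,T)$. From $|\beta_i(t)-a_i|\le\Lambda(s_i-t)$ we see that $\beta$ ends at $P$. Its length on $[T-\sigma_0,T)$ is at most $1$, and Theorem \ref{one} applies. The statement for the left side follows by reflection. \qed

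\begin{Theorem}\label{main}
Let $u$ be the maximal solution of (\ref{sys}) for a smooth datum. Suppose that $T<\infty$ and that $u$ takes its values in a compact subset of $\Omega$. Then the singular points form a nonempty compact set. Let $(T,x_-)$ and $(T,x_+)$ be its leftmost and rightmost points.

(i) Suppose that the system is totally linearly degenerate. Then for every $\delta>0$ the profile $u(T,\cdot)$ has infinite variation on $(x_--\delta,x_-)$ and on $(x_+,x_++\delta)$. In particular, $u(t,\cdot)$ does not converge in distributions to a function of locally bounded variation as $t\to T$. Moreover, the variation of $u(t,\cdot)$ tends to infinity on each side of every singular point.

(ii) For any hyperbolic system, suppose that $u(t,\cdot)$ converges in distributions to a function of locally bounded variation. Then at each of the points $(T,x_\pm)$ some family focuses which is not linearly degenerate.
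\end{Theorem}

\noindent {\em Proof.} By (\ref{labels}) and (\ref{tr}) we have $|D_kw_k|\le C|w|^2$. Take the trapezoids from the proof of Theorem \ref{small} with $t_0=0$ and any $x_0$. The maximum $N(s)$ of $|w|$ on them satisfies
$$N(s)\le N(0)+C\int_0^sN^2\,dt .$$
Hence $N\le2N(0)$ as soon as $N(0)\le1/(2CT)$. Since $u_0'$ tends to zero at infinity, $u_x$ is bounded on $[0,T)\times\{|x|\ge R\}$ for some $R$. So the singular set is compact. If it were empty, $u_x$ would be bounded on all of $[0,T)\times\R$, contrary to Theorem \ref{loc}.

All points to the right of $x_+$ are regular, and $(T,x_+)$ is not. By Theorem \ref{side}(b), either (H) fails at $(T,x_+)$, or $u(T,\cdot)$ has infinite variation on every interval $(x_+,x_++\delta)$. The same holds on the left of $x_-$. A distributional limit of $u(t,\cdot)$ agrees with $u(T,\cdot)$ on the regular set. This proves (ii) and the first two assertions of (i). The last assertion of (i) is Theorem \ref{side}(a). \qed

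\bigskip

\noindent Finally we express the result in terms of weak solutions. Let $\Omega$ be convex and $A=Df$. Let $\eta$ be an entropy with $D^2\eta>0$ and with flux $q$, so that $Dq=D\eta\,Df$. An {\em admissible solution} is a map $v$ on $[0,\infty)\times\R$, weakly continuous in $t$, which takes its values in a compact subset of $\Omega$ on each bounded time interval and satisfies
$$v_t+f(v)_x=0,\qquad\eta(v)_t+q(v)_x\le0$$
weakly, both with the initial values included. By the theorem of Dafermos and DiPerna (\cite{da}, Chapter V), an admissible solution coincides with a Lipschitz solution that has the same datum and values in a compact subset of $\Omega$, for as long as the latter exists.

\begin{Theorem}\label{weak}
Let such a system be totally linearly degenerate, and let $v$ be an admissible solution with a smooth datum. If $v(t,\cdot)$ has locally bounded variation for each $t$, then $v$ is smooth on $[0,\infty)\times\R$.
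\end{Theorem}

\noindent {\em Proof.} Let $u$ be the maximal smooth solution, defined on $[0,T)$. By the theorem just quoted, $u=v$ there. If $T$ were finite, $u$ would stay in a compact subset of $\Omega$, and $u(t,\cdot)$ would converge weakly to $v(T,\cdot)$. This contradicts Theorem \ref{main}(i). \qed

\section{Summary}

\noindent Consider a smooth solution of a totally linearly degenerate system on $[0,T)\times\R$, with values in a compact set of states. For a point $P$ of the line $t=T$, Theorems \ref{one} and \ref{side} show that the following statements are equivalent:

\bigskip

\noindent the gradient is bounded near $P$

\medskip

\noindent $\leftrightarrow$ every characteristic ending at $P$ has an image of finite length

\medskip

\noindent $\leftrightarrow$ one characteristic ending at $P$ has an image of finite length

\medskip

\noindent $\leftrightarrow$ the variation on some interval to one side of $P$ stays bounded along a sequence of times tending to $T$

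\medskip

\noindent $\leftrightarrow$ on some open interval to one side of $P$ the solution is regular at time $T$ and has finite variation.

\bigskip

\noindent The first statement obviously implies the others. The converse implications need no smallness, no Riemann invariants, no conservation form and no entropy. Thus a bounded solution with a smooth datum can break down only by oscillating with infinite variation, and never by forming a shock. For a general hyperbolic system the same equivalences hold at every point at which none of the nondegenerate families focuses.

\end{document}
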